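\documentclass[11pt,a4paper]{article}

\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{cite}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cV}{\mathcal V}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
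\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dive}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Complex Deformations and the Reachable Space of the\\
Heat Equation in Several Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The states that the heat equation can reach from the boundary of a
domain $\Omega\subset\R^n$ extend holomorphically to
$\cE(\Omega)=\{x+\ii y:|y|<\dist(x,\R^n\setminus\Omega)\}$. For an
interval they form exactly the Bergman space of $\cE(\Omega)$. In higher
dimensions an approximate converse is known for balls. We determine how
far this description persists. For a ball in any dimension we identify
the space reached by $L^2$ Dirichlet controls, and we compute the
minimal control energy as an explicit quadratic form. The space is a
weighted Bergman space in two dimensions and a Hardy space in three. For
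every other bounded connected open set with $n\ge2$, even the
approximate converse fails: some rational function without poles on
$\overline{\cE(\Omega)}$ is not the final state of any solution,
whatever the boundary data. This failure persists under holomorphic
lower-order terms. Both results use an extension theorem, which we prove
by realizing the equation on complex deformations of a ball as a
sectorial divergence-form problem on the fixed real ball. On convex
domains the correct description is by finite sums of functions that are
holomorphic over circumscribed balls.
\end{abstract}

\section{Introduction}\label{sec:intro}

\subsection{Problem and main contribution}

A boundary control can steer any initial temperature to zero, but
parabolic smoothing severely restricts the other attainable targets. Let
$\Omega\subset\R^n$ be a bounded smooth domain, and consider
\begin{equation}\label{eq:control}
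\partial_tu=\Delta u\ \text{ in }(0,T)\times\Omega,\qquad
u=g\ \text{ on }(0,T)\times\partial\Omega,\qquad u(0)=0 .
\end{equation}
The \emph{reachable space} $\cR_T(\Omega)$ is the set of states $u(T)$
obtained with $g\in L^2((0,T)\times\partial\Omega)$. The problem of
describing it goes back to Fattorini and Russell~\cite{FR}.

Reachable states extend holomorphically to
\[
\cE(\Omega)=\{x+\ii y\in\C^n:\ |y|<\dist(x,\R^n\setminus\Omega)\}.
\]
For an interval this set is a square, and Hartmann and Orsoni~\cite{HO}
proved that $\cR_T(\Omega)$ is its Bergman space. For $n\ge2$,
Strohmaier and Waters~\cite{SW} obtained
\begin{equation}\label{eq:SW}
\cO\big(\overline{\cE(\Omega)}\big)\subset\cR_T(\Omega)
\subset\cO\big(\cE(\Omega)\big),
\end{equation}
where the space on the left consists of functions holomorphic near the
closure. They proved the second inclusion for Lipschitz domains, and the
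first for balls only. This leaves two questions which, to our knowledge,
have remained open.
\begin{enumerate}[label=(Q\arabic*)]
\item What is the exact reachable space of a ball when $n\ge2$?
\item For which other domains does the first inclusion in
\eqref{eq:SW} hold?
\end{enumerate}
We answer both. The answer to the second is that there are none.

Our starting point is an idea from electromagnetic scattering.
Escapil-Inchausp\'e and Jerez-Hanckes~\cite{EJ} study boundary operators
on complex deformations of a surface, subject to the separation
inequality $\Re[(z-w)\cdot(z-w)]>0$ between deformed points. They place
the whole deformation in the coefficients of a sectorial divergence-form
problem on a fixed real domain. They identify its solution at real
parameters and continue the identity analytically. The set $\cE(\Omega)$
consists of precisely those $z$ that satisfy the separation inequality
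against every $w\in\R^n\setminus\Omega$. A parabolic version of their
construction therefore reaches all of $\cE(\Omega)$, and it needs no
formula for the heat kernel.

\medskip
\noindent\textbf{Main results.} Theorem~\ref{thm:extension} extends final
states to $\cE(U)$, for any open set $U$ and any operator
$\Delta+b\cdot\nabla+V$ with holomorphic coefficients.
Theorem~\ref{thm:ball} identifies the reachable space of the ball in
every dimension, together with its norm.
Corollary~\ref{cor:lowdim} writes it out for $n\le3$. For the unit disc
it consists of the holomorphic functions on $\{|x|+|y|<1\}\subset\C^2$
with
\[
\int_{|x|+|y|<1}
\frac{|f(x+\ii y)|^2\,dx\,dy}
{\sqrt{\big(1-(|x|+|y|)^2\big)\big(1-(|x|-|y|)^2\big)}}<\infty .
\]
Theorem~\ref{thm:rigidity} constructs an unreachable rational function in
$\cO(\overline{\cE(\Omega)})$ whenever $n\ge2$ and $\Omega$ is not a
ball. Consequently the first inclusion in \eqref{eq:SW} characterizes
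balls (Corollary~\ref{cor:iff}). Proposition~\ref{prop:convex} gives a
valid replacement for it on convex domains.

\subsection{Relation to previous work}\label{sec:previous}

The one-dimensional theory is complete. Martin, Rosier and
Rouchon~\cite{MRR} showed that functions holomorphic on a large enough
disc are reachable. Dard\'e and Ervedoza~\cite{DE} reduced the disc to a
neighbourhood of the square. Hartmann, Kellay and Tucsnak~\cite{HKT}
placed the reachable space between the Hardy--Smirnov and Bergman
spaces. It was then written as a sum of Bergman spaces on two
sectors~\cite{Orsoni,KNT}, and a separation of singularities identified
this sum in Ref.~\cite{HO}. Behind these results is the isometry of
Aikawa, Hayashi and Saitoh~\cite{AHS} for the half-line. Our energy
identity is an analogue of that isometry for the ball. For $n=1$ it
recovers the theorem of Ref.~\cite{HO} without separating singularities.

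In several dimensions, Ervedoza and Zuazua~\cite{EZ} gave sufficient
conditions for reachability in terms of eigenfunction expansions. The
work closest to ours is Ref.~\cite{SW}, where the converse for balls is
obtained by the Wick rotation $z\mapsto\ii z$. Ervedoza and
Tendani-Soler~\cite{ETS} extended that sufficient condition, still on the
ball, to equations with lower-order terms and to small solutions of
semilinear equations. These sufficient conditions require holomorphy
beyond $\cE(\Omega)$. Theorem~\ref{thm:ball} closes the remaining gap for
the heat equation, and Theorem~\ref{thm:rigidity} shows that the
restriction to balls cannot be removed.

Finally, we record the origin of our tools. The fixed-domain realization
is taken from Ref.~\cite{EJ}; see Ref.~\cite{HDP} for later work on
shape holomorphy over Lipschitz surfaces. Deformation parameters have
long been used to prove local analyticity of parabolic
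solutions~\cite{Angenent,EPS}. Here sectoriality on an explicit parameter
set gives the full domain of holomorphy. For $b=0$ and $V=0$,
Theorem~\ref{thm:extension} follows from Ref.~\cite{SW}, and we claim no
novelty in that case. The distribution in our energy identity is the one
that expresses \'Asgeirsson's mean value theorem; it and its closed form
are found in H\"ormander's work~\cite{Hor1,Hor2}. The test integral of
Lemma~\ref{lem:nosplit} is an FBI transform~\cite{Sj}, and the convex
cells of Lemma~\ref{lem:contact} are those of the Delaunay decomposition.

\subsection{Proof strategy and organization}

If $u$ solves the heat equation and is holomorphic in $z=x+\ii y$, then
\[
\partial_t|u|^2=\tfrac12(\Delta_x-\Delta_y)|u|^2 .
\]
\'Asgeirsson's theorem for this ultrahyperbolic operator yields a
quadratic form $\cN$ on the complexified ball with
\begin{equation}\label{eq:balance}
\frac{d}{dt}\,\cN(u)=\int_{\Sp}|u(\omega)|^2\,d\sigma
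-\int_{\Sp}|u(\ii\omega)|^2\,d\sigma .
\end{equation}
Energy enters through the real unit sphere $\Sp$ and leaves through its
complex copy $\ii\Sp$. We show that $\cN$ is exactly the minimal control
energy.

For other domains we apply the extension theorem to pieces of a
solution. A partition of unity writes any final state as a sum of
functions, each generated by sources near one boundary point. Each
summand extends to a domain larger than $\cE(\Omega)$. In one complex
variable, a function holomorphic on an intersection of domains always
splits in this way. In several variables it need not. The splitting
fails as soon as some inscribed ball touches the boundary in at least
two points, all lying in a hyperplane. Every domain other than a ball
contains such an inscribed ball.

Section~\ref{sec:setting} fixes the notation, and
Section~\ref{sec:deform} proves the extension theorem.
Sections~\ref{sec:ball} and~\ref{sec:rigidity} answer (Q1) and (Q2).
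Section~\ref{sec:convex} treats convex domains, and
Section~\ref{sec:open} lists what remains open. Two computations are
deferred to the appendices.

\section{Geometry, final states and reachable spaces}\label{sec:setting}

\subsection{The complex domain}

Functions are complex valued. The product $z\cdot w=\sum_jz_jw_j$ is
bilinear, and $z^2:=z\cdot z$ for $z\in\C^n$. For an open set
$U\subset\R^n$ put $d_U=\dist(\cdot,\R^n\setminus U)$. Since
$\Re(x+\ii y-p)^2=|x-p|^2-|y|^2$ for real $p$,
\begin{equation}\label{eq:E}
\cE(U):=\{x+\ii y:|y|<d_U(x)\}
=\{z:\Re(z-p)^2>0\text{ for all }p\in\R^n\setminus U\}.
\end{equation}
In particular $\cE(U\cap U')=\cE(U)\cap\cE(U')$. Each $z\in\cE(U)$ is
joined to $\Re z$ by a segment in $\cE(U)$. Hence two holomorphic
functions on $\cE(U)$ that agree on $U$ coincide, and we identify a
function on $U$ with its extension when there is one. For compact
$K\subset\C^n$, $\cO(K)$ denotes the functions holomorphic on some
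neighbourhood of $K$.

We write $\B$ for the open unit ball of $\R^n$, $\Sp$ for its boundary,
and $\sigma$ for surface measure on $\Sp$ (counting measure if $n=1$).
The convex set
\[
\cE:=\cE(\B)=\{x+\ii y:|x|+|y|<1\}
\]
satisfies $\cE(B(x_0,R))=x_0+R\,\cE$.

\subsection{Final states and boundary controls}

Let $L=\Delta+b\cdot\nabla+V$, with $b$ and $V$ smooth on $U$.

\begin{definition}[Final states]\label{def:final}
A function $f$ on $U$ belongs to $\cF_L(U)$ if there are $\tau>0$ and
$u\in C^\infty([-\tau,0]\times U)$ with $\partial_tu=Lu$ and
$u(0,\cdot)=f$.
\end{definition}

The definition imposes nothing at $t=-\tau$ and nothing near
$\partial U$. A function outside $\cF_L(U)$ is therefore unreachable for
every initial state and every type of boundary control.

We use two standard facts about \eqref{eq:control}. First, it has a
unique solution by transposition in $C([0,T];H^{-1}(\Omega))$, depending
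continuously on $g$; see Chap.~10 of Ref.~\cite{TW}. This solution is
smooth in $[0,T]\times\Omega$, so $\cR_T(\Omega)\subset\cF_\Delta(\Omega)$.
Second, the system is null controllable in every time~\cite{LR,TW}. In
terms of the Dirichlet semigroup this reads
\begin{equation}\label{eq:null}
e^{T\Delta}H^{-1}(\Omega)\subset\cR_T(\Omega)\qquad\text{for every }T>0 .
\end{equation}

\section{Complex-deformed parabolic problems}\label{sec:deform}

\subsection{The extension theorem}

\begin{theorem}[Holomorphic extension of final states]
\label{thm:extension}
Let $U\subset\R^n$ be open, and let $b$ and $V$ be holomorphic on
$\cE(U)$. Then $\cF_L(U)\subset\cO(\cE(U))$.
\end{theorem}

\subsection{Proof by a fixed-domain construction}

Let $u$ and $f$ be as in Definition~\ref{def:final}, and put
$I=(-\tau,0)$. Fix a ball $B=B(x_0,R)$ with $\overline B\subset U$, and
let $0<R_0<R$. Choose $\psi_0\in C_c^\infty(B)$ with
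\[
0\le\psi_0\le d_B,\qquad|\nabla\psi_0|\le1,\qquad
\psi_0=R_0\ \text{ on a ball $B'$ centred at $x_0$}.
\]
A mollification of $\min\{R_0,(d_B-\epsilon)_+\}$ with small
$\epsilon>0$ will do. Set $\psi(t,x)=(1+t/\tau)\psi_0(x)$. For
$\zeta\in\cE$ define the affine-parametric deformation
\begin{equation}\label{eq:deformation}
r_\zeta(t,x)=x+\psi(t,x)\,\zeta,\qquad
F_\zeta=D_xr_\zeta=\mathrm{Id}+\zeta\,(\nabla\psi)^\top,\qquad
J_\zeta=\det F_\zeta .
\end{equation}
It is the identity at $t=-\tau$ and near $\partial B$.

\begin{lemma}[Complex separation and ellipticity]\label{lem:elliptic}
Let $\zeta\in\cE$ and $m_\zeta=(1-|\Re\zeta|)^2-|\Im\zeta|^2>0$. On
$\overline I\times\overline B$, the map $r_\zeta$ takes values in
$\cE(U)$, the matrix $F_\zeta$ is invertible, and
$\cA_\zeta:=F_\zeta^{-1}F_\zeta^{-\top}$ satisfies
\begin{equation}\label{eq:sectorial}
\Re\big(\cA_\zeta\xi\cdot\overline\xi\,\big)\ge\tfrac1{16}m_\zeta|\xi|^2,
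\qquad\xi\in\C^n .
\end{equation}
\end{lemma}

\begin{proof}
Since $d_U>\psi$ on $\overline B$, we have
$d_U(\Re r_\zeta)>\psi\,(1-|\Re\zeta|)\ge|\Im r_\zeta|$. This is the
first assertion. For real $\xi$,
\[
\Re(F_\zeta\xi)^2
=|\xi+(\nabla\psi\cdot\xi)\Re\zeta|^2-(\nabla\psi\cdot\xi)^2|\Im\zeta|^2
\ge m_\zeta|\xi|^2 .
\]
The matrix $M=F_\zeta^\top F_\zeta$ is symmetric. It follows that
$\Re(M\eta\cdot\overline\eta)\ge m_\zeta|\eta|^2$ for all $\eta\in\C^n$,
so $M$ is invertible, with inverse $\cA_\zeta$. Taking $\xi=M\eta$ and
using $\|M\|\le4$ gives \eqref{eq:sectorial}.
\end{proof}

\begin{proposition}[Pulled-back realization]\label{prop:realization}
There is a holomorphic map $\cE\ni\zeta\mapsto f_\zeta\in L^2(B)$ such
that $f_\zeta(x)=f(x+\psi_0(x)\zeta)$ for real $\zeta$.
\end{proposition}

\begin{proof}
For real $\zeta$ the function $w(t,x)=u(t,r_\zeta(t,x))$ satisfies
\[
(\nabla u)\circ r_\zeta=F_\zeta^{-\top}\nabla w,\qquad
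(\Delta u)\circ r_\zeta=J_\zeta^{-1}\dive(J_\zeta\cA_\zeta\nabla w).
\]
Hence $\mathsf P_\zeta w=0$, where
\begin{align*}
\mathsf P_\zeta w&:=\partial_tw-\dive(\cA_\zeta\nabla w)
-b_\zeta\cdot\nabla w-(V\circ r_\zeta)\,w,\\
b_\zeta&:=J_\zeta^{-1}\cA_\zeta\nabla J_\zeta
+F_\zeta^{-1}\big(b\circ r_\zeta+(\partial_t\psi)\,\zeta\big).
\end{align*}
By Lemma~\ref{lem:elliptic} these coefficients are defined for every
$\zeta\in\cE$. They are holomorphic in $\zeta$ with values in
$C(\overline I\times\overline B)$. Let
\[
\mathcal X=\{v\in L^2(I;H^1_0(B))\cap H^1(I;H^{-1}(B)):v(-\tau)=0\}
\subset C(\overline I;L^2(B)).
\]
By \eqref{eq:sectorial} the spatial part of $\mathsf P_\zeta$ satisfies a
G\aa rding inequality. Lions's theorem (Chap.~3 of Ref.~\cite{LM}) then
shows that $\mathsf P_\zeta:\mathcal X\to L^2(I;H^{-1}(B))$ is an
isomorphism. It depends holomorphically on $\zeta$ in operator norm, and
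so does its inverse.

Let $h_\zeta\in L^2(I;H^{-1}(B))$ be the result of applying the
differential expression $\mathsf P_\zeta$ to the fixed smooth function
$u$. Put $w_\zeta=u-\mathsf P_\zeta^{-1}h_\zeta$ and
$f_\zeta=w_\zeta(0)$. Then $f_\zeta$ is holomorphic in $\zeta$. For real
$\zeta$, the function $w$ above agrees with $u$ at $t=-\tau$ and near
$\partial B$. Thus $u-w\in\mathcal X$, and uniqueness gives $w_\zeta=w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extension}]
On $B'$ we have $f_\zeta(x)=f(x+R_0\zeta)$ for real $\zeta$. Hence, for
every multi-index $\alpha$,
\[
\partial_x^\alpha f_\zeta=R_0^{-|\alpha|}\,\partial_\zeta^\alpha f_\zeta
\qquad\text{in }\mathcal D'(B').
\]
By the identity theorem this holds for all $\zeta\in\cE$. The right-hand
side is holomorphic with values in $L^2(B')$. Therefore
$\zeta\mapsto f_\zeta|_{B'}$ is holomorphic with values in $H^k(B')$ for
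every $k$, and we may evaluate at $x_0$. The function
$\zeta\mapsto f_\zeta(x_0)$ is holomorphic on $\cE$ and equals
$f(x_0+R_0\zeta)$ for real $\zeta$. So $f$ extends to
$\cE(B(x_0,R_0))$. These sets cover $\cE(U)$. Two such extensions agree
on $\cE(B_1)\cap\cE(B_2)=\cE(B_1\cap B_2)$, because they agree on
$B_1\cap B_2$.
\end{proof}

\section{The reachable space of the ball}\label{sec:ball}

\subsection{An exact energy identity}

We use Theorem~7.3.2 of Ref.~\cite{Hor1}. It states that if $\mu$ is a
compactly supported distribution, $P$ is a polynomial, and
$\widehat\mu/P$ is entire, then $P(D)W=\mu$ has a unique compactly
supported solution. Moreover the supports of $W$ and $\mu$ have the same
convex hull.

The Fourier transform of $\sigma$ is $j(\xi^2)$ with $j$ entire, and
$j(\xi^2)-j(\eta^2)$ is divisible by $\xi^2-\eta^2$. Hence there is a
unique compactly supported distribution $W$ on $\R^n_x\times\R^n_y=\C^n$
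with
\begin{equation}\label{eq:W}
\tfrac12(\Delta_x-\Delta_y)W=\sigma\otimes\delta_0-\delta_0\otimes\sigma .
\end{equation}
It is real, and its support lies in $\overline\cE$. For
$f,h\in\cO(\overline\cE)$ define
\[
\cN(f,h)=\langle W,f\overline h\rangle,\qquad\cN(f)=\cN(f,f).
\]
This form is continuous under uniform convergence on any fixed
neighbourhood of $\overline\cE$.

\begin{lemma}[Explicit form of $\cN$]\label{lem:explicit}
Let $A(x,y)=\big(1-(|x|+|y|)^2\big)\big(1-(|x|-|y|)^2\big)$. For every
polynomial $f$, the number $\cN(f)$ is the value at $\alpha=(1-n)/2$ of
the analytic continuation of
\[
\alpha\longmapsto\frac{\pi^{(1-n)/2}}{\Gamma(\alpha+1)}
\int_\cE|f|^2\,(A/4)^\alpha\,dx\,dy,\qquad\Re\alpha>-1 .
\]
For $n\le3$ and every $f\in\cO(\overline\cE)$,
\begin{equation}\label{eq:explicit}
\cN(f)=
\begin{cases}
\displaystyle\int_\cE|f|^2\,dx\,dy,&n=1,\\[2ex]
\displaystyle\frac2\pi\int_\cE|f|^2A^{-1/2}\,dx\,dy,&n=2,\\[2ex]
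\displaystyle\frac1{2\pi}\int_0^1\!\!\int_\Sp\!\int_\Sp
\big|f\big(s\omega+\ii(1-s)\omega'\big)\big|^2
s(1-s)\,d\sigma(\omega)\,d\sigma(\omega')\,ds,&n=3 .
\end{cases}
\end{equation}
\end{lemma}

The proof is a moment computation, given in Appendix~\ref{app:moments}.

\begin{lemma}[Energy identity]\label{lem:energy}
Write $\Delta=\sum_j\partial_{z_j}^2$ on holomorphic functions. For
$f,h\in\cO(\overline\cE)$,
\[
\cN(\Delta f,h)+\cN(f,\Delta h)
=\int_\Sp f(\omega)\overline{h(\omega)}\,d\sigma
-\int_\Sp f(\ii\omega)\overline{h(\ii\omega)}\,d\sigma .
\]
\end{lemma}

\begin{proof}
We have
$\frac12(\Delta_x-\Delta_y)=\sum_j(\partial_{z_j}^2+\partial_{\bar z_j}^2)$.
This operator maps $f\overline h$ to
$(\Delta f)\overline h+f\,\overline{\Delta h}$. Now test \eqref{eq:W}
with $f\overline h$.
\end{proof}

\subsection{The minimal control energy}

Let $\mathcal G=L^2((-\infty,0)\times\Sp)$. For $g\in\mathcal G$, let
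$\Phi g$ be the state at time $0$ produced by $g$ from rest at
$t=-\infty$. The Dirichlet semigroup is exponentially stable, so
$\Phi:\mathcal G\to H^{-1}(\B)$ is bounded. It is characterized by
\begin{equation}\label{eq:Phi}
\langle\Phi g,\phi\rangle
=-\int_{-\infty}^0\!\int_\Sp g\,e^{\lambda t}\,\partial_{\mathbf n}\phi
\,d\sigma\,dt
\end{equation}
for every real Dirichlet eigenfunction $\phi$, where
$-\Delta\phi=\lambda\phi$. The range $\cR=\Phi\mathcal G$ is a Hilbert
space, continuously embedded in $H^{-1}(\B)$, for the norm
\[
\|f\|_\cR=\min\{\|g\|_{\mathcal G}:\Phi g=f\}.
\]
If $\Pi$ is the orthogonal projection onto $(\ker\Phi)^\perp$, then
$\|\Phi g\|_\cR=\|\Pi g\|_{\mathcal G}$. The part of a control acting
before time $-T$ contributes an element of $e^{T\Delta}H^{-1}(\B)$.
Therefore \eqref{eq:null} gives
\begin{equation}\label{eq:RT}
\cR=\cR_T(\B)\qquad\text{for every }T>0 .
\end{equation}

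Fix real homogeneous harmonic polynomials $Y$ that form an orthonormal
basis of $L^2(\Sp)$. For $Y$ of degree $\ell$ put
\begin{equation}\label{eq:Bessel}
e_{Y,s}(z)=Y(z)\,E_\ell(s\,z^2),\qquad
E_\ell(w)=\sum_{k\ge0}\frac{(w/4)^k}{k!\,(\ell+n/2)_k}
=\prod_{m\ge1}\Big(1+\frac w{\lambda_{\ell,m}}\Big).
\end{equation}
Here $(a)_k=\Gamma(a+k)/\Gamma(a)$. The product is the classical one for
the Bessel function $J_{\ell+n/2-1}$, whose positive zeros
$\lambda_{\ell,m}^{1/2}$ are simple~\cite{AAR}. One has
$\Delta e_{Y,s}=s\,e_{Y,s}$. The functions $e_{Y,-\lambda_{\ell,m}}$ form
a complete system of Dirichlet eigenfunctions, and their normal
derivatives are nonzero multiples of $Y$. Green's formula and
\eqref{eq:Phi} give
\begin{equation}\label{eq:exp}
\Phi(e^{st}Y)=e_{Y,s}/E_\ell(s),\qquad s>0 .
\end{equation}
Let $\cV$ be the span of the $e_{Y,s}$ with $s>0$. The controls
$e^{st}Y$ span a dense subspace of $\mathcal G$, so $\cV$ is dense in
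$\cR$.

\begin{proposition}[Isometry]\label{prop:isometry}
Every $f\in\cO(\overline\cE)$ belongs to $\cR$, and $\|f\|_\cR^2=\cN(f)$.
\end{proposition}

\begin{proof}
\emph{The subspace $\cV$.} By \eqref{eq:Phi}, the space
$(\ker\Phi)^\perp$ is the closed span of the functions
$e^{\lambda_{\ell,m}t}Y$. In particular $\Pi$ acts on each harmonic
separately. The Laplace transform identifies $L^2(-\infty,0)$ with the
Hardy space $H^2$ of the right half-plane. For $s>0$ it sends $e^{st}$ to
the reproducing kernel $k_s=1/(\,\cdot+s)$. The orthogonal complement of
$\{k_{\lambda_{\ell,m}}\}_{m\ge1}$ is $\Theta_\ell H^2$, where
\[
\Theta_\ell(s)=\prod_m\frac{\lambda_{\ell,m}-s}{\lambda_{\ell,m}+s}
=\frac{E_\ell(-s)}{E_\ell(s)}
\]
is the Blaschke product with these zeros. The projection of $k_s$ onto
$\Theta_\ell H^2$ is $\Theta_\ell(s)\,\Theta_\ell k_s$. Hence
\[
\big\langle\Pi(e^{st}Y),e^{s't}Y'\big\rangle_{\mathcal G}
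=\delta_{YY'}\,\frac{1-\Theta_\ell(s)\Theta_\ell(s')}{s+s'},
\]
and \eqref{eq:exp} yields
\begin{equation}\label{eq:Gram}
\langle e_{Y,s},e_{Y',s'}\rangle_\cR
=\delta_{YY'}\,
\frac{E_\ell(s)E_\ell(s')-E_\ell(-s)E_\ell(-s')}{s+s'} .
\end{equation}
For $\omega\in\Sp$ we have $e_{Y,s}(\omega)=E_\ell(s)Y(\omega)$ and
$e_{Y,s}(\ii\omega)=\ii^\ell E_\ell(-s)Y(\omega)$. By
Lemma~\ref{lem:energy}, $\cN(e_{Y,s},e_{Y',s'})$ also equals the
right-hand side of \eqref{eq:Gram}. The two forms thus agree on $\cV$.

\emph{General functions.} The closure of $\cV$ in $\cO(\C^n)$ contains
the $s$-derivatives of $e_{Y,s}$ at $s=0$. These are nonzero multiples of
$Y(z)(z^2)^k$, and they span all polynomials. A function
$f\in\cO(\overline\cE)$ is holomorphic near $\rho\overline\cE$ for some
$\rho>1$. This set is compact and convex, so the Oka--Weil theorem
approximates $f$ uniformly on it by polynomials, and hence by elements
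$f_k\in\cV$. Then $\|f_k-f_l\|_\cR^2=\cN(f_k-f_l)\to0$. The limit of
$f_k$ in $\cR$ is $f$, because $\cR$ embeds in $H^{-1}(\B)$. Finally
$\|f\|_\cR^2=\lim\cN(f_k)=\cN(f)$.
\end{proof}

For $0<r<1$ write $f_r(z)=f(rz)$.

\begin{lemma}[Dilations]\label{lem:dilation}
If $f\in\cR$, then $f_r\in\cR$ and $\|f_r\|_\cR\le r^{-1}\|f\|_\cR$.
Moreover $f_r\to f$ in $\cR$ as $r\uparrow1$.
\end{lemma}

\begin{proof}
The function
\[
\mu_\ell(s)=r^\ell\,\frac{E_\ell(r^2s)}{E_\ell(s)}
=r^\ell\prod_m\frac{\lambda_{\ell,m}+r^2s}{\lambda_{\ell,m}+s}
\]
is holomorphic and bounded by $1$ for $\Re s>0$, and real for $s>0$. The
adjoint of multiplication by $\mu_\ell$ on $H^2$ is a contraction that
sends $k_s$ to $\mu_\ell(s)k_s$. The substitution $t\mapsto r^2t$ has
norm $r^{-1}$ on $\mathcal G$. So there is an operator $M_r$ on
$\mathcal G$ with
\[
\|M_r\|\le r^{-1},\qquad M_r(e^{st}Y)=\mu_\ell(s)\,e^{r^2st}Y .
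\]
Since $(e_{Y,s})_r=r^\ell e_{Y,r^2s}$, formula \eqref{eq:exp} gives
$(\Phi g)_r=\Phi M_rg$ for $g=e^{st}Y$. By continuity this holds for
every $g\in\mathcal G$, which proves the bound. For $f\in\cV$ we have
$\|f_r-f\|_\cR^2=\cN(f_r-f)\to0$. The general case follows from the bound
and the density of $\cV$.
\end{proof}

\subsection{The characterization}

\begin{theorem}[Reachable space of the ball]\label{thm:ball}
For every $n\ge1$ and $T>0$,
\[
\cR_T(\B)=\Big\{f\in\cO(\cE):\ \liminf_{r\uparrow1}\cN(f_r)<\infty\Big\}.
\]
For $f$ in this space,
\[
\lim_{r\uparrow1}\cN(f_r)
=\min\Big\{\int_{-\infty}^0\!\int_\Sp|g|^2\,d\sigma\,dt:\ \Phi g=f\Big\}.
\]
\end{theorem}

\begin{proof}
By \eqref{eq:RT} we may work with $\cR$. If $f\in\cR$, then
$f\in\cO(\cE)$ by Theorem~\ref{thm:extension}, so
$f_r\in\cO(\overline\cE)$. Proposition~\ref{prop:isometry} and
Lemma~\ref{lem:dilation} give $\cN(f_r)=\|f_r\|_\cR^2\to\|f\|_\cR^2$.

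Conversely, let $f\in\cO(\cE)$, and suppose that $\cN(f_r)$ is bounded
along a sequence $r\uparrow1$. By Proposition~\ref{prop:isometry} the
functions $f_r$ are bounded in $\cR$ along that sequence. A subsequence
converges weakly in $\cR$, and hence in $\mathcal D'(\B)$. Its limit is
$f$, so $f\in\cR$.
\end{proof}

\begin{corollary}[Dimensions one, two and three]\label{cor:lowdim}
For $n=1$, $\cR_T(\B)$ is the Bergman space $\cO(\cE)\cap L^2(\cE)$. For
$n=2$, it is the weighted Bergman space
$\cO(\cE)\cap L^2(\cE,A^{-1/2}dx\,dy)$. In both cases the integral in
\eqref{eq:explicit} equals $\|f\|_\cR^2$. For $n=3$, it is the Hardy
space of those $f\in\cO(\cE)$ for which the boundary integrals
\eqref{eq:explicit} of $f_r$ stay bounded as $r\uparrow1$.
\end{corollary}

\begin{proof}
The case $n=3$ restates the theorem. For $n=1$ use
$\cN(f_r)=r^{-2}\int_{r\cE}|f|^2$. Let $n=2$. If $f\in\cR$, then $f_r$ is
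Cauchy in $L^2(\cE,A^{-1/2}dx\,dy)$ by Lemma~\ref{lem:dilation} and
Proposition~\ref{prop:isometry}. Its limit there is $f$, and the norms
converge. Conversely, Appendix~\ref{app:disc} shows that
$\liminf_{r\uparrow1}\cN(f_r)\le C\int_\cE|f|^2A^{-1/2}$ for every
$f\in\cO(\cE)$.
\end{proof}

\section{Failure of the holomorphic description on other domains}
\label{sec:rigidity}

Throughout this section $n\ge2$, and vectors are written as
$z=(z',z_n)$.

\subsection{Inscribed balls}

\begin{lemma}[A flat contact set]\label{lem:contact}
Let $\Omega$ be a bounded connected open set that is not a ball. Then
there is an open ball $B\subset\Omega$ whose contact set
$\Sigma=\partial B\setminus\Omega$ has at least two points and lies in a
hyperplane.
\end{lemma}

\begin{proof}
For $x\in\Omega$ let $\Sigma(x)$ be the contact set of
$B(x,d_\Omega(x))$, and let $C(x)$ be its convex hull. For $q\in\Omega$
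consider
\[
H_q(x)=d_\Omega(x)^2-|x-q|^2=\min_{p\notin\Omega}\ell_{p}(x),
\qquad\ell_p(x)=|x-p|^2-|x-q|^2 .
\]
Each $\ell_p$ is affine, with gradient $2(q-p)$. So $H_q$ is concave, and
its superdifferential at $x\in\Omega$ is $2(q-C(x))$. It is positive at
$q$ and nonpositive outside $\Omega$. Hence it attains its maximum, and
its maximizers are exactly the $x\in\Omega$ with $q\in C(x)$.

Suppose that the conclusion fails. If $x$ maximizes $H_q$, then
$\Sigma(x)$ has at least two points, since its convex hull meets
$\Omega$. Thus $\Sigma(x)$ lies in no hyperplane, and $C(x)$ has nonempty
interior.

The maximizer is unique. Indeed, if $x\ne\widetilde x$ are maximizers,
then so is their midpoint $\bar x$. For $p\in\Sigma(\bar x)$ the affine
function $\ell_p$ lies above $H_q$ and touches it at $\bar x$. This forces
$\ell_p(x)=\ell_p(\widetilde x)$, that is,
$(x-\widetilde x)\cdot(q-p)=0$. So $\Sigma(\bar x)$ lies in a hyperplane,
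which we have excluded.

By uniqueness and compactness, the maximizer $x(q)$ depends continuously
on $q$. The interiors of the sets $C(x(q))$ are nonempty open subsets of
$\Omega$. By uniqueness again, they are disjoint for distinct values of
$x(q)$. The continuous map $q\mapsto x(q)$ therefore has countable range,
and it is constant because $\Omega$ is connected. If $x$ is its value,
then
\[
B(x,d_\Omega(x))\subset\Omega\subset C(x)\subset\overline{B(x,d_\Omega(x))}.
\]
Hence $\Omega$ is a ball, contrary to assumption.
\end{proof}

\subsection{A function that does not split}

\begin{lemma}[Obstruction to splitting]\label{lem:nosplit}
Let $0<\gamma\le1$ and $\eta=\gamma^2/128$. Let
$\nu_1,\dots,\nu_m\in\R^n$ have the form $\nu_j=(\nu_j',1)$ with
$|\nu_j'|\ge\gamma$, and let $G_j$ be holomorphic on
\[
D_j=\{Z\in\C^n:\ |Z|<1,\ \nu_j\cdot\Re Z>\eta\}.
\]
If $0<\epsilon\le\eta$, then $\sum_jG_j$ does not coincide with
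$1/(Z_n+\epsilon)$ on $\bigcap_jD_j$.
\end{lemma}

\begin{proof}
Let $P=\{\xi\in\R^n:|\xi'|\le\frac12,\ |\xi_n|\le\frac12\}$ and
$\Gamma=2\eta e_n+\ii P\subset\bigcap_jD_j$. For $\lambda>0$ define
\[
I_\lambda(G)=\int_\Gamma G(Z)\,e^{\lambda\Psi(Z)}\,
dZ_1\wedge\dots\wedge dZ_n,\qquad\Psi(Z)=Z_n+Z\cdot Z .
\]
For real $a$ and $\xi$ we have $\Re\Psi(a+\ii\xi)=a_n+|a|^2-|\xi|^2$.

\emph{The summands.} The unit vector
$v_j=|\nu_j|^{-1}(\nu_j'/|\nu_j'|,\,-|\nu_j'|)$ is orthogonal to $\nu_j$,
and its last component is at most $-\gamma/2$. Put
$a(s)=2\eta e_n+sv_j$ for $0\le s\le\gamma/4$. The points $a(s)+\ii\xi$
with $\xi\in P$ form a compact subset of $D_j$, and
\[
a(s)_n+|a(s)|^2\le4\eta-\tfrac12\gamma s+s^2 .
\]
The integrand is a closed form. By Stokes's theorem we may replace
$\Gamma$ by the face $s=\gamma/4$ together with the lateral boundary
$\xi\in\partial P$. On the first, $\Re\Psi\le4\eta-\gamma^2/16=-4\eta$.
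On the second, $\Re\Psi\le4\eta-\frac14\le-4\eta$. Hence
\begin{equation}\label{eq:upper}
I_\lambda(G_j)=O(e^{-4\eta\lambda})\qquad\text{as }\lambda\to\infty .
\end{equation}

\emph{The pole.} For $G=1/(Z_n+\epsilon)$ the integral factors. The
integral in $Z'$ has modulus
$\int_{|\xi'|\le1/2}e^{-\lambda|\xi'|^2}d\xi'\sim(\pi/\lambda)^{(n-1)/2}$.
In the integral in $Z_n$, move the segment to $\Re Z_n=-\frac14$. On the
new segment and on the two horizontal sides,
$\Re(Z_n+Z_n^2)\le-\frac3{16}$. The pole contributes
$2\pi\ii\,e^{\lambda(\epsilon^2-\epsilon)}$. Thus
$|I_\lambda(G)|\ge c\,\lambda^{-(n-1)/2}e^{-\eta\lambda}$ for large
$\lambda$, with $c>0$. By \eqref{eq:upper}, $G$ is not the sum of the
$G_j$.
\end{proof}

\subsection{The rigidity theorem}

\begin{theorem}[Unreachable holomorphic states]\label{thm:rigidity}
Let $n\ge2$, and let $\Omega\subset\R^n$ be a bounded connected open set
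that is not a ball. Let $L=\Delta+b\cdot\nabla+V$, with $b$ and $V$
holomorphic near $\overline{\cE(\Omega)}$. Then there are a quadratic
polynomial $Q$ and $\eps_0>0$ such that
\[
\frac1{Q+\eps}\in\cO\big(\overline{\cE(\Omega)}\big)\setminus\cF_L(\Omega)
\qquad\text{for }0<\eps\le\eps_0 .
\]
\end{theorem}

\begin{proof}
\emph{The polynomial.} Take $B$ and $\Sigma$ from
Lemma~\ref{lem:contact}. After a rigid motion, $B=B(0,R)$ and the last
coordinate is constant on $\Sigma$. Let $p_*$ be the midpoint of two
distinct points $p_+,p_-\in\Sigma$, so that $|p_*|<R$. Put
\[
z_*=\ii Re_n,\qquad Q(z)=(z-p_*)^2-(z_*-p_*)^2 .
\]
For real $p$, the expression $(z-p)^2-(z_*-p)^2$ is affine in $p$, and
$\Re(z_*-p)^2=|p|^2-R^2$. Therefore
\begin{equation}\label{eq:affine}
\Re(z-p)^2=\Re\big[Q(z)-2(p-p_*)\cdot(z-z_*)\big]+|p|^2-R^2 .
\end{equation}
Averaging \eqref{eq:affine} over $p=p_\pm$ and using \eqref{eq:E} gives
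$\Re Q\ge0$ on $\overline{\cE(\Omega)}$. So
$1/(Q+\eps)\in\cO(\overline{\cE(\Omega)})$ for every $\eps>0$.

\emph{Coordinates and constants.} We have $Q(z_*)=0$ and
$\partial_{z_n}Q(z_*)=2(\ii R-p_{*,n})\ne0$. Hence
$z\mapsto(z',Q(z))$ is biholomorphic near $z_*$, and it sends $z_*$ to
$0$. Its inverse $\Xi$ is defined on some ball $|Z|<r_0$, where
$|\Xi(Z)-z_*|\le M|Z|$. We choose constants in the following order.
\begin{enumerate}[label=(\alph*)]
\item $\gamma=\min\{1,2(R-|p_*|)\}$, $\eta=\gamma^2/128$ and
$\beta=\eta/(4M)$.
\item $\kappa>0$ is so small that, with $\widetilde B=B(0,R+\kappa)$, the
coefficients are holomorphic near $\overline{\cE(\widetilde B)}$, and
every point of $K=\overline{\widetilde B}\setminus\Omega$ is within
$\beta/3$ of $\Sigma$. This is possible because the compact sets $K$
decrease to $\Sigma$ as $\kappa\downarrow0$.
\item $0<r<\min\{r_0,\kappa/(2M)\}$ and $\eps_0=\eta r$.
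\item $0<\delta<\min\{R,\beta/3,\eta r/(4R)\}$.
\end{enumerate}
Let $K_\delta$ be the closed $\delta$-neighbourhood of $K$. Cover it by
finitely many balls $B(p_j,\beta)$ with $p_j\in\Sigma$, $1\le j\le m$,
and put $K_j=K_\delta\cap\overline{B(p_j,\beta)}$.

\emph{Splitting a final state.} Suppose that $0<\eps\le\eps_0$ and that
$1/(Q+\eps)=u(0,\cdot)$ for a solution $u$ on $[-\tau,0]\times\Omega$.
Take a smooth function $\chi$ that vanishes near $K$ and equals $1$
outside $K_\delta$. Then $\chi u$, extended by zero, is smooth on
$[-\tau,0]\times\overline{\widetilde B}$. The function
$h=(\partial_t-L)(\chi u)$ vanishes for $x\notin K_\delta$.

Choose $\varphi_j\in C_c^\infty(B(p_j,\beta))$ with $\sum_j\varphi_j=1$
on $K_\delta$. Let $u_j$ solve $(\partial_t-L)u_j=\varphi_jh$ in
$(-\tau,0]\times\widetilde B$ with zero initial and Dirichlet data, and
put $u_0=\chi u-\sum_{j\ge1}u_j$. These functions are smooth in
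$(-\tau,0]\times\widetilde B$. The function $u_0$ solves the homogeneous
equation in $\widetilde B$, and $u_j$ solves it in
$\widetilde B\setminus K_j$. By Theorem~\ref{thm:extension}, the
functions $f_j=u_j(0,\cdot)$ satisfy
\[
f_0\in\cO(\cE(\widetilde B)),\qquad
f_j\in\cO(\cE(\widetilde B\setminus K_j))\quad(1\le j\le m).
\]
On $\widetilde B\setminus K_\delta\subset\Omega$ we have $\chi=1$.
Consequently
\begin{equation}\label{eq:split}
\frac1{Q+\eps}=\sum_{j=0}^mf_j\qquad\text{on }
\cE(\widetilde B\setminus K_\delta)
=\bigcap_{j\ge1}\cE(\widetilde B\setminus K_j).
\end{equation}

\emph{The contradiction.} Put $\nu_j=(-2(p_j'-p_*'),1)$. Since
$p_{j,n}=p_{*,n}$, we have $|\nu_j'|=2|p_j-p_*|\ge\gamma$. Let $D_j$ be
as in Lemma~\ref{lem:nosplit}. Take $Z\in D_j$ and $z=\Xi(rZ)$, so that
$z'=rZ'$, $Q(z)=rZ_n$ and $|z-z_*|\le Mr$. Then
\[
|\Re z|+|\Im z|\le R+2Mr<R+\kappa ,
\]
so $z\in\cE(\widetilde B)$. For $p\in K_j$ we have $|p-p_j|\le\beta$ and
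$|p|\ge R-\delta$, and \eqref{eq:affine} gives
\[
\Re(z-p)^2\ \ge\ r\,\nu_j\cdot\Re Z-2\beta Mr-2R\delta\ >\ 0 .
\]
By \eqref{eq:E}, $z\in\cE(\widetilde B\setminus K_j)$. Hence
$G_j(Z)=r f_j(\Xi(rZ))$ is holomorphic on $D_j$ for $j\ge1$. We add to
$G_1$ the function $rf_0(\Xi(rZ))$, which is also holomorphic on $D_1$.
Now \eqref{eq:split} reads
\[
\sum_{j=1}^mG_j=\frac1{Z_n+\eps/r}\qquad\text{on }\bigcap_jD_j .
\]
Since $\eps/r\le\eta$, this contradicts Lemma~\ref{lem:nosplit}.
\end{proof}

\begin{corollary}[A characterization of balls]\label{cor:iff}
Let $n\ge2$ and $T>0$, and let $\Omega\subset\R^n$ be a bounded connected
smooth domain. Then $\cO(\overline{\cE(\Omega)})\subset\cR_T(\Omega)$ if
and only if $\Omega$ is a ball.
\end{corollary}

\begin{proof}
For a ball, rescale and use Proposition~\ref{prop:isometry} with
\eqref{eq:RT}. Otherwise apply Theorem~\ref{thm:rigidity} with $L=\Delta$.
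\end{proof}

\begin{remark}[Real targets and an example]
For $L=\Delta$, the real or the imaginary part of $1/(Q+\eps)$ on
$\Omega$ is a real unreachable target. It also extends past
$\overline{\cE(\Omega)}$, since that set is invariant under conjugation.
For an ellipse centred at the origin, with minor semi-axis $R$ and a
strictly longer major one, we may take $B=B(0,R)$ and $p_*=0$. The
unreachable state is then Runge's function $1/(|x|^2+R^2+\eps)$ with
$\eps$ small.
\end{remark}

\section{Implications for convex domains}\label{sec:convex}

By Corollary~\ref{cor:iff}, a space that contains
$\cO(\overline{\cE(\Omega)})$ can be the reachable space only if $\Omega$
is a ball. This excludes the usual Bergman, Hardy and Sobolev spaces on
$\cE(\Omega)$. On convex domains, the splitting used in the proof is
itself the right condition.

\begin{proposition}[Description by sums]\label{prop:convex}
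Let $\Omega$ be a bounded convex open set. For a function $f$ on $\Omega$
the following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $f$ is the restriction of an element of $\cF_\Delta(U)$, for some
open set $U\supset\overline\Omega$.
\item $f=f_1+\dots+f_m$, where $f_j\in\cO(\overline{\cE(B_j)})$ and each
$B_j$ is an open ball containing $\Omega$.
\end{enumerate}
If $\Omega$ is smooth, every such $f$ lies in $\cR_T(\Omega)$, and every
element of $\cR_T(\Omega)$ satisfies \textup{(ii)} on each convex open
set $\Omega'\Subset\Omega$.
\end{proposition}

\begin{proof}
Assume (ii). Each $f_j$ lies in $\cO(\overline{\cE(B_j')})$ for a
slightly larger concentric ball $B_j'$. By
Proposition~\ref{prop:isometry} and \eqref{eq:RT}, $f_j\in\cR_T(B_j')$.
The sum of the corresponding solutions is smooth on
$[0,T]\times\bigcap_jB_j'$ and vanishes at $t=0$. This proves (i). If
$\Omega$ is smooth, the trace of that sum on $\partial\Omega$ is a
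control that reaches $f$.

Assume (i), with solution $u$. Take $\chi\in C_c^\infty(U)$ equal to $1$
near $\overline\Omega$. Then $h=(\partial_t-\Delta)(\chi u)$ has spatial
support in a compact set $K$ disjoint from $\overline\Omega$. By
convexity, each point of $K$ lies outside some closed ball containing
$\overline\Omega$. So there are finitely many balls $B_j\supset\Omega$
and functions $\varphi_j\in C_c^\infty(\R^n\setminus\overline{B_j})$ with
$\sum_j\varphi_j=1$ on $K$. Let $u_j$ be the Duhamel solution in $\R^n$
with source $\varphi_jh$. It solves the heat equation near
$\overline{B_j}$, and $\chi u-\sum_ju_j$ solves it in all of $\R^n$.
Theorem~\ref{thm:extension} now gives (ii).

The last assertion is the implication (i)$\Rightarrow$(ii) for $\Omega'$,
with $U=\Omega$.
\end{proof}

\section{Extensions and open problems}\label{sec:open}

We have not obtained an exact description of $\cR_T(\Omega)$, with its
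Hilbert norm, for domains other than balls. Proposition~\ref{prop:convex}
has the precision of \eqref{eq:SW}, not that of Theorem~\ref{thm:ball}.
An exact version would have to describe a continuous superposition of
holomorphic functions indexed by the boundary. For nonconvex domains one
would also need a converse theorem for the exterior of a ball.

The threshold $\eps_0$ in Theorem~\ref{thm:rigidity} is not optimized.
Even for Runge's function on an ellipse, we do not know the value of
$\eps$ at which the state becomes reachable.

Finally, the principal part has been the Euclidean Laplacian throughout.
The pullback of Section~\ref{sec:deform} makes sense for an analytic
metric, but the region where it is sectorial is then no longer explicit.
It would be interesting to know which metrics admit an identity like
\eqref{eq:balance}.

\section{Conclusions}

The one-dimensional description of reachable states by holomorphic
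functions on $\cE(\Omega)$ carries over to balls in every dimension.
There the minimal control energy is the quadratic form given by
\'Asgeirsson's mean value theorem. It carries over to no other bounded
connected domain. The reason is that a final state must split according
to the location of its sources, and in several complex variables this is
a genuine restriction. Solving the complex-deformed equation on a fixed
real domain supplies the holomorphic extension of each piece, also in the
presence of lower-order terms.

\appendix

\section{Moments of the \'Asgeirsson distribution}\label{app:moments}

We prove Lemma~\ref{lem:explicit}. Write $a=|x|^2$, $c=|y|^2$, $h=n/2$
and $|\Sp|=\sigma(\Sp)=2\pi^h/\Gamma(h)$. By uniqueness, $W$ is invariant
under $O(n)\times O(n)$. A compactly supported invariant distribution is
determined by its moments $m_{jk}=\langle W,a^jc^k\rangle$. Testing
\eqref{eq:W} with $a^jc^k$ gives
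\[
2j(j+h-1)\,m_{j-1,k}-2k(k+h-1)\,m_{j,k-1}=|\Sp|\,(\delta_{k0}-\delta_{j0}).
\]
These relations determine the moments by induction on $k$, and their
solution is
\begin{equation}\label{eq:moments}
m_{jk}=\frac{|\Sp|}2\,\frac{j!\,k!\,(h)_j\,(h)_k}{(j+k+1)!\,(h)_{j+k+1}} .
\end{equation}

The substitution $a=pq$, $c=(1-p)(1-q)$ maps $\{0<q<p<1\}$ bijectively
onto $\{a,c>0,\ \sqrt a+\sqrt c<1\}$. Its Jacobian is $p-q$, and
$A=(p-q)^2$. Put $v=j+h$, $w=k+h$ and $\theta=\alpha+\frac12$. For
$\Re\alpha>-1$,
\[
\int_\cE a^jc^kA^\alpha\,dx\,dy
=\frac{|\Sp|^2}8\int_0^1\!\!\int_0^1
(pq)^{v-1}\big((1-p)(1-q)\big)^{w-1}|p-q|^{2\theta}\,dp\,dq .
\]
By Selberg's formula (Chap.~8 of Ref.~\cite{AAR}), the double integral
equals
\[
S_{jk}(\theta)\,\frac{\Gamma(1+2\theta)}{\Gamma(1+\theta)},\qquad
S_{jk}(\theta):=\frac{\Gamma(v)\Gamma(w)\Gamma(v+\theta)\Gamma(w+\theta)}
{\Gamma(v+w+\theta)\Gamma(v+w+2\theta)} .
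\]
The duplication formula gives
$\Gamma(1+2\theta)/\Gamma(1+\theta)=4^\theta\,\Gamma(\alpha+1)/\sqrt\pi$.
Hence
\[
\frac1{\Gamma(\alpha+1)}\int_\cE a^jc^k(A/4)^\alpha\,dx\,dy
=\frac{|\Sp|^2}{4\sqrt\pi}\,S_{jk}(\theta).
\]
The right-hand side is holomorphic for $\Re\theta>-h$. At $\theta=1-h$,
that is, at $\alpha=(1-n)/2$, it equals $\pi^{(n-1)/2}m_{jk}$. Averaging
$|f|^2$ over $O(n)\times O(n)$ now proves the first assertion.

For $n=1$ and $n=2$ the exponent $(1-n)/2$ exceeds $-1$. No continuation
is needed, and we obtain the first two lines of \eqref{eq:explicit}. For
$n=3$, the measure in the third line has moments
\[
8\pi\int_0^1s^{2j+1}(1-s)^{2k+1}\,ds
=8\pi\,\frac{(2j+1)!\,(2k+1)!}{(2j+2k+3)!}.
\]
This agrees with \eqref{eq:moments}, because
$j!\,(3/2)_j=4^{-j}(2j+1)!$. \qed

\section{Dilations in the planar weighted Bergman space}\label{app:disc}

Let $n=2$ and $f\in\cO(\cE)$, and suppose that
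$\mathcal I=\int_\cE|f|^2A^{-1/2}$ is finite. We show that
$\liminf_{r\uparrow1}\cN(f_r)\lesssim\mathcal I$. All implicit constants
are absolute.

Put $\varrho(z)=1-|x|-|y|$ and $\mu(z)=2\min\{|x|,|y|\}$. For
$\frac12\le r\le1$ and $z\in r\cE$ we have $A(z/r)\simeq t(t+\mu)$, where
$t=r-|x|-|y|$. The function $t\mapsto(t(t+\mu))^{-1/2}$ is decreasing.
Changing variables and averaging in $r$, we find for
$0<\epsilon\le\frac12$ that
\begin{align*}
\frac1\epsilon\int_{1-\epsilon}^1\cN(f_r)\,dr
&\lesssim\int_\cE|f|^2\,\frac1\varrho\int_0^\varrho
\frac{dt}{\sqrt{t(t+\mu)}}\,dx\,dy\\
&\lesssim\mathcal I+\int_{\{\mu<\varrho\}}
\frac{|f|^2}\varrho\,\log\frac\varrho\mu\,dx\,dy .
\end{align*}

It remains to bound the last term. Let $\mu(z)<\varrho(z)$. On the ball
$B_z\subset\C^2$ with centre $z$ and radius $\varrho(z)/4$, we have
$\frac12\varrho(z)\le\varrho\le\frac32\varrho(z)$ and
$A^{-1/2}\simeq1/\varrho(z)$. By the sub-mean value inequality,
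\[
\frac{|f(z)|^2}{\varrho(z)}\lesssim\varrho(z)^{-4}\int_{B_z}|f|^2A^{-1/2}.
\]
Insert this bound and apply Fubini's theorem. The last term is then at
most a constant multiple of
\[
\int_\cE|f(w)|^2A(w)^{-1/2}\,\varrho(w)^{-4}
\int_{|z-w|<\varrho(w)}
\Big(\log_+\frac{\varrho(w)}{|\Re z|}+\log_+\frac{\varrho(w)}{|\Im z|}\Big)
\,dz\,dw ,
\]
where $dz$ and $dw$ denote Lebesgue measure on $\C^2$. The inner integral
is $O(\varrho(w)^4)$, so this expression is $O(\mathcal I)$. Letting
$\epsilon\downarrow0$ proves the claim. \qed

\begin{thebibliography}{99}

\bibitem{AHS} H.~Aikawa, N.~Hayashi and S.~Saitoh, The Bergman space on a
sector and the heat equation, \emph{Complex Variables Theory Appl.}
\textbf{15} (1990) 27--36.

\bibitem{AAR} G.~E.~Andrews, R.~Askey and R.~Roy, \emph{Special
Functions} (Cambridge University Press, 1999).

\bibitem{Angenent} S.~B.~Angenent, Nonlinear analytic semiflows,
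\emph{Proc. Roy. Soc. Edinburgh Sect. A} \textbf{115} (1990) 91--107.

\bibitem{DE} J.~Dard\'e and S.~Ervedoza, On the reachable set for the
one-dimensional heat equation, \emph{SIAM J. Control Optim.} \textbf{56}
(2018) 1692--1715.

\bibitem{ETS} S.~Ervedoza and A.~Tendani-Soler, On the reachable space
for parabolic equations, arXiv preprint (2025).

\bibitem{EZ} S.~Ervedoza and E.~Zuazua, Sharp observability estimates for
heat equations, \emph{Arch. Ration. Mech. Anal.} \textbf{202} (2011)
975--1017.

\bibitem{EJ} P.~Escapil-Inchausp\'e and C.~Jerez-Hanckes, Shape
holomorphy and sparse approximation of the Maxwell electric field
integral operator, arXiv preprint (September 2026).

\bibitem{EPS} J.~Escher, J.~Pr\"uss and G.~Simonett, A new approach to
the regularity of solutions for parabolic equations, in \emph{Evolution
Equations}, Lecture Notes in Pure and Appl. Math. 234 (Dekker, 2003).

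\bibitem{FR} H.~O.~Fattorini and D.~L.~Russell, Exact controllability
theorems for linear parabolic equations in one space dimension,
\emph{Arch. Ration. Mech. Anal.} \textbf{43} (1971) 272--292.

\bibitem{HKT} A.~Hartmann, K.~Kellay and M.~Tucsnak, From the reachable
space of the heat equation to Hilbert spaces of holomorphic functions,
\emph{J. Eur. Math. Soc.} \textbf{22} (2020) 3417--3440.

\bibitem{HO} A.~Hartmann and M.-A.~Orsoni, Separation of singularities
for the Bergman space and application to control theory, \emph{J. Math.
Pures Appl.} \textbf{150} (2021) 181--201.

\bibitem{HDP} F.~Henr\'iquez, J.~D\"olz and J.~Pinto, Shape holomorphy of
the Calder\'on projector on Lipschitz surfaces: frequency-explicit bounds
for the Helmholtz operator, arXiv:2611.12659 (2026).

\bibitem{Hor1} L.~H\"ormander, \emph{The Analysis of Linear Partial
Differential Operators I}, 2nd edn. (Springer, 1990).

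\bibitem{Hor2} L.~H\"ormander, Asgeirsson's mean value theorem and
related identities, \emph{J. Funct. Anal.} \textbf{184} (2001) 377--401.

\bibitem{KNT} K.~Kellay, T.~Normand and M.~Tucsnak, Sharp reachability
results for the heat equation in one space dimension, \emph{Anal. PDE}
\textbf{15} (2022) 891--920.

\bibitem{LR} G.~Lebeau and L.~Robbiano, Contr\^ole exact de l'\'equation
de la chaleur, \emph{Comm. Partial Differential Equations} \textbf{20}
(1995) 335--356.

\bibitem{LM} J.-L.~Lions and E.~Magenes, \emph{Non-Homogeneous Boundary
Value Problems and Applications I} (Springer, 1972).

\bibitem{MRR} P.~Martin, L.~Rosier and P.~Rouchon, On the reachable
states for the boundary control of the heat equation, \emph{Appl. Math.
Res. Express} (2016) 181--216.

\bibitem{Orsoni} M.-A.~Orsoni, Reachable states and holomorphic function
spaces for the 1-D heat equation, \emph{J. Funct. Anal.} \textbf{280}
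(2021) 108852.

\bibitem{Sj} J.~Sj\"ostrand, Singularit\'es analytiques microlocales,
\emph{Ast\'erisque} \textbf{95} (1982).

\bibitem{SW} A.~Strohmaier and A.~Waters, Analytic properties of heat
equation solutions and reachable sets, \emph{Math. Z.} \textbf{302}
(2022) 259--274.

\bibitem{TW} M.~Tucsnak and G.~Weiss, \emph{Observation and Control for
Operator Semigroups} (Birkh\"auser, 2009).

\end{thebibliography}

\end{document}
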